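\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thmINTRO}{Theorem}
\renewcommand{\thethmINTRO}{\Alph{thmINTRO}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{Topologically knotted Lagrangian spheres and orbifolds with a single node}
\author{Claude}
\date{Autonomous unpublished manuscript}

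\begin{abstract}
We construct a closed simply connected symplectic four-manifold with infinitely many homologous Lagrangian spheres whose complements have pairwise non-isomorphic fundamental groups. After a perturbation of the symplectic form, the same holds for symplectic spheres. More generally, for a large class of finitely presented groups $\Lambda$, all quotients of $\Lambda$ by one relation occur in a single homology class. The construction uses the dictionary between Lagrangian spheres, $A_1$-singularities and equivariant objects. The dictionary also gives a restriction on the groups that can occur.
\end{abstract}

\maketitle

\section{Introduction}

The Lagrangian knot problem asks in how many different ways a homology class of a symplectic four-manifold can be represented by a Lagrangian surface. See Eliashberg--Polterovich \cite{EP97} for the problem and \cite{PS24} for a recent survey. For tori there can be infinitely many smooth isotopy classes, as shown by Vidussi \cite{Vi06} and Fintushel--Stern \cite{FS04}. For spheres the known results point the other way. Homologous Lagrangian spheres are smoothly isotopic in $T^*S^2$ \cite{EP93}, in $S^2\times S^2$ \cite{Hi04} and in all rational surfaces \cite{BLW14}. Seidel's symplectically knotted spheres \cite{Se99} are smoothly isotopic as well. This leaves two questions.

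\smallskip
\emph{Are homologous Lagrangian spheres in a closed simply connected symplectic four-manifold smoothly isotopic? Do they at least fall into finitely many isotopy classes?}
\smallskip

Both answers are negative, already in the topological category.

\begin{thmINTRO}[Section~\ref{sec:proof}]\label{thm:A}
There are a closed simply connected symplectic four-manifold $(X,\omega)$ and homologous Lagrangian spheres $L_1,L_2,\ldots\subset X$ such that the groups $\pi_1(X\setminus L_k)$ are finite of pairwise different orders. Moreover, $X$ has a symplectic form $\omega'$ for which every $L_k$ is smoothly isotopic to a symplectic sphere.
\end{thmINTRO}

The spheres $L_k$ are therefore homotopic, but no homeomorphism of $X$ maps one of them to another. To our knowledge, not even two homologous Lagrangian spheres with different complements were known in a closed simply connected four-manifold. The last statement is a genus zero counterpart of the infinite families of symplectic surfaces found in \cite{FS99} for tori and in \cite{PPV07} for higher genus. Our spheres have square $-2$, whereas homologous symplectic spheres of square $-1$ are isotopic \cite{McD90}.

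The starting point is an idea of Adaloglou and Hauber \cite{AH26}. A neighbourhood of a Lagrangian sphere and a neighbourhood of the $A_1$-singularity $\C^2/\Z_2$ differ only in their cores. By exchanging these cores they turn embedding problems for codisc bundles into $\Z_2$-equivariant ones. We apply the exchange to closed manifolds, where it relates
\[
\text{Lagrangian spheres}\ \longleftrightarrow\ \text{orbifolds with one $A_1$-point}\ \longleftrightarrow\ \text{$\Lambda$-equivariant objects}.
\]
The covering group is now the knot group $\Lambda=\pi_1(X\setminus L)$ itself. We read this dictionary from right to left, starting from the group. Write $\Alt_n$ for the alternating group and $\ncl{\lambda}$ for the normal closure of $\lambda$.

\begin{thmINTRO}[Section~\ref{sec:proof}]\label{thm:B}
There is an integer $n\geq5$ with the following property. Let $\Lambda$ be a finitely presented group that is normally generated by a subgroup isomorphic to $\Alt_n$. Then there are a closed simply connected symplectic four-manifold $(X,\omega)$ and homologous Lagrangian spheres $L_\lambda\subset X$, one for each $\lambda\in\Lambda$, with
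\[
\pi_1(X\setminus L_\lambda)\cong\Lambda/\ncl{\lambda}.
\]
Moreover, $X$ has a symplectic form $\omega'$ for which every $L_\lambda$ is smoothly isotopic to a symplectic sphere.
\end{thmINTRO}

The proof has two steps. We first describe an orbifold fibred by surfaces, with a single $A_1$-point, whose monodromy preserves a $\Lambda$-covering of the fibre. The monodromy around the singular fibre is the square $t_\gamma^2$ of a Dehn twist. Exchanging the singular point for a Lagrangian sphere splits this fibre in two. There are now loops with monodromy $t_\gamma$, and $t_\gamma$ does not preserve the covering. In the second step we move a regular fibre along such loops and form a fibre sum along it. The manifold does not depend on the loop, but the complement of the sphere does.

The next result shows that small groups cannot be used.

\begin{thmINTRO}[Section~\ref{sec:comments}]\label{thm:C}
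Let $L$ be a Lagrangian sphere in a closed symplectic four-manifold $X$. In every finite-dimensional unitary representation of $\pi_1(X\setminus L)$, the $(-1)$-eigenspace of the meridian has dimension divisible by $4$.
\end{thmINTRO}

The closest earlier result in the smooth category is due to Hughes and Ruberman \cite{HR24}. Answering a question of Kronheimer, they constructed smooth surfaces of any given square with non-simply connected complement in simply connected four-manifolds. In the four-ball, Lagrangian discs with the same boundary and different exteriors were found by Li and Tange \cite{LT21}. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM25} found products of Dehn twists that are homologically trivial but smoothly non-trivial. Moving a sphere by such a map does not change its complement.

Several of our tools are borrowed. Prescribing fundamental groups through sums and monodromy goes back to \cite{Go95,ABKP00}, and cancelling Dehn twists by commutators to \cite{KO01}. That a fibre sum is unchanged when it is twisted by a monodromy element is used in \cite{Au05}. Surgeries that preserve an ambient manifold and change the complement of a curve appear in \cite{ADK03}.

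\subsection*{Open questions}
a) Can $X$ in Theorem~\ref{thm:A} be a complex projective surface? Our manifolds are very large and we do not know whether they are K\"ahler.

b) Which groups are fundamental groups of complements of Lagrangian spheres? There is a wide gap between Theorems~\ref{thm:B} and~\ref{thm:C}, and we have not tried to minimise $n$.

c) Are there homologous Lagrangian spheres whose complements are homeomorphic but not diffeomorphic?

\section{Background}

\subsection{Notation}
Surfaces are compact and oriented. For a surface $\Sigma$ with boundary, $\Mod(\Sigma)$ is the group of isotopy classes of diffeomorphisms supported in the interior, and $t_c$ is the right-handed twist along $c$. If $\partial\Sigma$ is connected, we put the base point on it, so that $\Mod(\Sigma)$ acts on $\pi_1\Sigma$. We also write $\partial\Sigma$ for the boundary loop $\prod[a_i,b_i]$. The summands of a boundary connected sum $\Sigma_1\natural\Sigma_2$ are viewed as subsurfaces of its interior, joined to the base point by arcs. Thus $\pi_1(\Sigma_1\natural\Sigma_2)=\pi_1\Sigma_1*\pi_1\Sigma_2$.

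The \emph{coinvariants} of a group under a set of automorphisms $f$ are its quotient by all relations $f(x)=x$. They only depend on the group generated by these automorphisms.

\subsection{Orbifold objects}\label{subsec:orb}
Both $T^*S^2\setminus 0_{S^2}$ and $(\C^2\setminus\{0\})/\Z_2$ are the symplectisation of the standard contact $\R P^3$. Hence the core of a Weinstein neighbourhood of a Lagrangian sphere $L\subset X$ can be exchanged for an $A_1$-point, as in \cite[Section 5]{AH26}. The result is a symplectic orbifold $\widehat X$ with one singular point and with regular locus $X\setminus L$. We have
\[
\pi_1(X\setminus L)=\pi_1^{\mathrm{orb}}(\widehat X),
\]
and the meridian of $L$ generates the image of the local group $\Z_2$. If this image is non-trivial, the universal orbifold cover of $\widehat X$ is a manifold on which $\pi_1(X\setminus L)$ acts with exactly one non-free orbit.

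\subsection{Mapping classes}
We use four standard facts.

\begin{enumerate}[(M1)]
\item If $\Sigma$ is connected and has genus at least $3$, then $\Mod(\Sigma)$ is perfect, for any number of boundary components \cite{Ko02}.

\item If $c$ is non-separating, the coinvariants of $\pi_1\Sigma$ under $t_c$ are $\pi_1\Sigma/\ncl{c}$. Indeed, $t_c$ inserts one copy of $c^{\pm1}$ at each crossing with $c$, and some loop crosses $c$ exactly once.

\item Let $\Sigma=\Sigma_1\natural\Sigma_2$, with summands of positive genus. Let $\Pi\subset\Mod(\Sigma)$ consist of the classes obtained by dragging $\Sigma_1$, like a disc, around $\Sigma_2$. They commute with $\Mod(\Sigma_1)$. By the Birman exact sequence \cite[Section 4.2]{FM12} there is a surjective homomorphism $\ell:\Pi\to\pi_1\Sigma_2$, whose kernel is generated by $t_{\partial\Sigma_1}$, such that modulo $\ncl{\partial\Sigma_1}$
\[
v(x)=\ell(v)^{-1}x\,\ell(v)\quad(x\in\pi_1\Sigma_1),\qquad v(y)=y\quad(y\in\pi_1\Sigma_2).
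\]
If $\ell(v)$ is a simple loop, then $v=t_{c'}t_{c''}^{-1}t_{\partial\Sigma_1}^j$ for some $j$. Here $c'$ and $c''$ are copies of the loop passing on the two sides of $\Sigma_1$.

\item Let $\Sigma=\Sigma'\natural T$, where $T$ is a one-holed torus with standard generators $d,e$. For each $w\in\pi_1\Sigma'$ there is a \emph{handle slide} $s_w\in\Mod(\Sigma)$ that preserves the curve $d$. On $\pi_1\Sigma/\ncl d=\pi_1\Sigma'*\langle e\rangle$ it fixes $\pi_1\Sigma'$ and sends $e$ to $ew$. It is obtained by cutting along $d$ and dragging one of the two new boundary circles around $\Sigma'$.
\end{enumerate}

\subsection{Fibred forms}\label{subsec:fibred}
Let $(F,\omega_F)$ be a closed connected surface with an area form. Let $D_0\subset F$ be a closed disc and put $F^\circ=F\setminus\Int D_0$. Fix a primitive $\vartheta_F$ of $\omega_F$ on $F^\circ$. Denote by $\cG$ the group of diffeomorphisms $f$ supported in $\Int F^\circ$ such that $f^*\vartheta_F-\vartheta_F$ is the differential of a function supported in $\Int F^\circ$.

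\begin{lemma}\label{lma:exact}
The map $\cG\to\Mod(F^\circ)$ is onto. Each element of its kernel is the time-one map of a Hamiltonian supported in $\Int F^\circ$.
\end{lemma}

\begin{proof}
By Moser's argument every class has an area-preserving representative $f$. The class of $f^*\vartheta_F-\vartheta_F$ in $H^1_c(\Int F^\circ;\R)$ can be cancelled by composing $f$ with the flow of a compactly supported symplectic vector field. An element of the kernel is symplectically isotopic to the identity, again by Moser's argument. This isotopy has zero flux, so it can be deformed to a Hamiltonian one \cite[Chapter 10]{MS17}.
\end{proof}

A \emph{fibration} is a proper map $\pi:E\to B$ from a four-manifold to a surface, with finitely many critical points and regular fibre $F$. A \emph{fibred form} is a closed two-form $\Omega$ that restricts to a positive area form on the fibres away from the critical points. It defines an area-preserving parallel transport. All our fibrations contain a product $D_0\times B$ on which $\Omega=\omega_F$, and we put $E^\circ=E\setminus(\Int D_0\times B)$.

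We call $\Omega$ \emph{flat} over an open set of regular values if it has rank two there. It is then locally the pull-back of $\omega_F$ to a product, and holonomy depends only on the homotopy class of a loop. We compose loops so that holonomy is a homomorphism. Every homomorphism $\pi_1B\to\cG$ is the holonomy of a flat fibred form. Two fibred forms that are flat near boundary circles with matching holonomy can be glued along them. The next lemma is Thurston's trick.

\begin{lemma}\label{lma:Thurston}
Let $B$ be closed, with an area form $\omega_B$. Suppose that near each critical point there are complex coordinates in which $\pi$ is holomorphic and $\Omega$ is the standard form. Then $\Omega+K\pi^*\omega_B$ is symplectic for all large $K$.
\end{lemma}

\begin{proof}
Near the critical points the form is K\"ahler for every $K\geq0$. On the compact remainder its square is $\Omega^2+2K\,\Omega\wedge\pi^*\omega_B$, and $\Omega\wedge\pi^*\omega_B$ is a volume form.
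\end{proof}

\section{The cores can be exchanged inside a fibration}\label{sec:core}

Let $\gamma$ be a simple closed curve that bounds a subsurface $P\subset\Int F^\circ$, and let $\Delta=\{|s|\leq2\}\subset\C$. We need the following fibred version of the exchange in Section~\ref{subsec:orb}.

\begin{proposition}\label{prop:block}
After rescaling $\omega_F$, there are a fibration $\pi:E\to\Delta$ with a fibred form $\Omega$, a sphere $L\subset\Int E^\circ$, and disjoint closed discs $U_\pm\subset\Int\Delta$ around $\pm1$ with the following properties.
\begin{enumerate}[(a)]
\item There are two critical points. They lie over $\pm1$ and are as in Lemma~\ref{lma:Thurston}. The form $\Omega$ is flat outside $U_+\cup U_-$. Its holonomy is $\tau$ around each $U_\pm$ and $\tau^2$ around $\partial\Delta$, where $\tau\in\cG$ represents $t_\gamma$.
\item We have $\Omega|_L=0$ and $\pi(L)=[-1,1]$.
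\item There are closed surfaces $C_\pm\subset\pi^{-1}(\pm1)\cap\Int E^\circ$ such that $C_+$ meets $L$ transversely in one point, and $[L]=[C_+]-[C_-]$ in $H_2(\Int E^\circ)$.
\item The inclusion of the fibre over $2i$ induces an isomorphism
$\pi_1F^\circ/\ncl{\gamma^2}\cong\pi_1(E^\circ\setminus L)$. The loop $\gamma$ is contractible in $E^\circ$.
\end{enumerate}
\end{proposition}

We obtain $E$ and its singular partner by pulling back one model, a variant of the standard fibration in \cite[Section 1]{Se03}. After rescaling, $\gamma=\{\mu=0\}$ has a neighbourhood $\{|\mu|<3\}\subset\Int F^\circ$ with $\omega_F=d\mu\wedge d\phi$, where $\phi\in\R/2\pi\Z$ and $P$ lies on the side $\mu\geq0$. On $\C^2$ put
\[
w=xy,\qquad \mu=\tfrac12(|x|^2-|y|^2),\qquad
\vartheta_0=\tfrac12\big(|x|^2\,d\arg x+|y|^2\,d\arg y\big).
\]
Set $\phi=\arg x$ where $\mu>0$ and $\phi=-\arg y$ where $\mu<0$. Then $(\mu,\phi,w)$ are coordinates on $\{\mu\neq0\}$, and there
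\[
\vartheta_0=\mu\,d\phi+\kappa\,d\arg w,\qquad \kappa=\tfrac12\big(\sqrt{\mu^2+|w|^2}-|\mu|\big).
\]
The form $\kappa\,d\arg w$ is smooth on $\{\mu\neq0\}$ and vanishes on the fibres of $w$. Choose a function $\chi(\mu)$ that is $0$ for $|\mu|\leq1$ and $1$ for $|\mu|\geq2$, and put
\[
\Omega=d(\vartheta_0-\chi\kappa\,d\arg w).
\]
This is the standard form for $|\mu|\leq1$ and equals $d\mu\wedge d\phi$ for $|\mu|\geq2$. So we can glue $\{|\mu|<3\}\subset\C^2$ to $(F\setminus\{|\mu|\leq2\})\times\C$. We get a fibration $w:\mathcal E\to\C$ with a fibred form $\Omega$, whose fibre over $1$ is $(F,\omega_F)$.

The holonomy $\tau$ around the unit circle is supported in $\{|\mu|\leq2\}$ and represents $t_\gamma$, by the Picard--Lefschetz theorem. The closed form $\tau^*\vartheta_F-\vartheta_F$ is supported in this annulus. Its class in $H^1_c(\Int F^\circ;\R)$ is thus a multiple of the dual of $[\gamma]=[\partial P]=0$. Hence $\tau\in\cG$.

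Let $r(w)=r_0(|w|)\,w/|w|$, where $r_0$ is smooth and positive on $(0,\infty)$, with $r_0(t)=t$ near $0$ and $r_0(t)=1$ for $t\geq\frac12$. Let $\chi_1:\Delta\to[0,1]$ be $1$ for $|s|\leq\frac32$ and $0$ near $\partial\Delta$. Define maps $\Delta\to\C$ by
\[
\widehat p(s)=r(-s^2),\qquad p(s)=r(\chi_1(s)-s^2),
\]
and let $\widehat E=\widehat p^{\,*}\mathcal E$ and $E=p^*\mathcal E$, with the pulled-back forms. The two spaces agree near $\partial\Delta$. The first has one singular point, modelled on $\{xy=-s^2\}=\C^2/\Z_2$. The second is smooth and contains
\[
L=\{(s,x,y)\mid s\in[-1,1],\ y=\bar x,\ |x|^2=p(s)\}.
\]
This is a smooth sphere, since $p>0$ on $(-1,1)$ and $p(s)=1-s^2$ near $\pm1$.

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Let $U_\pm$ be the two components of $\{|1-s^2|\leq\frac12\}$. Outside them $p$ takes values in the unit circle. There $\Omega$ is pulled back from a three-manifold, so it is flat, and the holonomy of a loop is $\tau$ raised to the winding number of $p$. The only zeros of $p$ are $\pm1$, and $p$ is biholomorphic near them. This proves (a). Part (b) holds because the plane $\{y=\bar x\}$ is Lagrangian.

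For (c), let $C_\pm$ be the component of the fibre over $\pm1$ on the side of $P$. Near the critical point it is the plane $\{y=0\}$, which is transverse to $\{y=\bar x\}$. The parts of the fibres over $[-1,1]$ on the side of $P$ form a three-chain. Its boundary is $C_+-C_--L$ for a suitable orientation of $L$.

For (d), let $A\subset E$ and $\widehat A\subset\widehat E$ be the regions $\{|\mu|\leq\frac52\}$. The circle acts on both by $(e^{it}x,e^{-it}y)$, and in both cases $(s,\mu)$ is the quotient map to the ball $\Delta\times[-\frac52,\frac52]$. The complement $A\setminus L$ is a principal circle bundle over the ball minus the segment $[-1,1]\times\{0\}$. The regular locus of $\widehat A$ is a principal circle bundle over the ball minus the origin. Both bases are collars of the boundary sphere, and the two bundles agree over this sphere. So the complements of the two cores are homeomorphic relative to the boundary.

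The regular locus of $\widehat A$ retracts to the link $\R P^3$ of the singular point. Therefore $\pi_1(A\setminus L)=\Z_2$. This group is generated by an orbit, that is, by $\gamma$. Now $E^\circ$ is the union of $A$ and $(F^\circ\setminus\{|\mu|<\frac52\})\times\Delta$. Compare this with the corresponding decomposition of the fibre over $2i$. By van Kampen's theorem the only change is that the group $\Z=\langle\gamma\rangle$ of the annulus is replaced by $\Z_2$. Finally, $\gamma$ is homotopic to the equator of $L$.
\end{proof}

\section{Proving the existence of the equivariant monodromy}\label{sec:algebra}

For a surjection $\rho:\pi_1F^\circ\to\Lambda$, put
\[
\cM=\{f\in\Mod(F^\circ)\mid\rho\circ f=\rho\}.
\]
These are the mapping classes that lift to the associated $\Lambda$-covering and fix its fibre over the base point. The equivariant side of the dictionary is provided by the following result.

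\begin{proposition}\label{prop:algebra}
There is an integer $n\geq5$ such that for every group $\Lambda$ as in Theorem~\ref{thm:B} there exist a surface $F^\circ$ with connected boundary, a separating curve $\gamma$, a non-separating curve $e$, a surjection $\rho:\pi_1F^\circ\to\Lambda$, and classes $f_1,f_1',\dots,f_g,f_g'\in\cM$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\rho(\partial F^\circ)=\rho(e)=1$, and $\sigma=\rho(\gamma)$ is an involution that normally generates $\Lambda$.
\item We have $t_\gamma^2=\prod_i[f_i,f_i']$.
\item The map $\rho$ identifies the coinvariants of $\pi_1F^\circ$ under the $f_i,f_i'$ with $\Lambda$.
\item For each $\lambda\in\Lambda$, the group generated by $t_\gamma$ and the $f_i,f_i'$ contains a class $f$ with $\rho(f(e))=\lambda$.
\end{enumerate}
\end{proposition}

We first define $n$ and $\rho$, and give the proof at the end of the section.

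Let $F_1$ be the boundary connected sum of a surface $P$ of genus $3$ and a one-holed torus. Denote its standard generators by $a_1,b_1,\dots,a_4,b_4$, and put $\gamma=\partial P$. By (M1) we can write
\begin{equation}\label{eq:comm}
t_\gamma^2=\prod_{i=1}^h[u_i,u_i'],\qquad u_i,u_i'\in\Mod(P).
\end{equation}
The group $\Mod(P)$ fixes the loops $\gamma$ and $\partial F_1$, so it acts on
\[
N=\pi_1F_1/\ncl{\partial F_1,\gamma^2}.
\]
The twist $t_\gamma$ conjugates $\pi_1P$ by $\gamma^{\pm1}$ and fixes $a_4,b_4$. Hence $t_\gamma^2$ acts trivially on $N$.

Let $\overline N$ be the quotient of $N$ by the intersection of the kernels of all homomorphisms $N\to\Alt_4$. This is a finite group on which $\Mod(P)$ acts. We write $\bar u$ for the automorphism induced by $u$. One homomorphism $N\to\Alt_4$ is given by
\[
a_1,b_4\mapsto(1\,2\,3),\qquad b_1,a_4\mapsto(1\,2\,4),\qquad a_2,b_2,a_3,b_3\mapsto1.
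\]
It sends $\gamma$ to a double transposition, which does not commute with $(1\,2\,3)$. So the image $\sigma\in\overline N$ of $\gamma$ is an involution that does not commute with the image of $a_1$. We choose $n\geq5$ and an embedding
\[
\overline N\rtimes\operatorname{Aut}(\overline N)\subset\Alt_n.
\]

Now let $\Lambda\supset\Alt_n$ be as in Theorem~\ref{thm:B}, with generators $\lambda_1,\dots,\lambda_k$. Put $F^\circ=F_1\natural F_2\natural F_3\natural F_4$, where $F_2,F_3,F_4$ have genus $h$, $k$ and $3$. Define $\rho$ on the four summands as follows.
\begin{itemize}
\item On $F_1$ it is the projection to $\overline N$.
\item On $F_2$ it sends the $i$th pair of standard generators $(\alpha_i,\alpha_i')$ to $(\bar u_i,\bar u_i')$.
\item On $F_3$ it sends the $j$th pair of standard generators to $(\lambda_j,1)$.
\item On $F_4$ it is trivial.
\end{itemize}
Then $\rho$ kills the boundary of each summand. For $F_2$ this follows from \eqref{eq:comm}, because $t_\gamma^2$ acts trivially on $\overline N$.

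\begin{lemma}\label{lma:kernel}
If $c$ is a simple closed curve disjoint from $F_4$ with $\rho(c)=1$, then $t_c\in[\cM,\cM]$.
\end{lemma}

\begin{proof}
Join $c$ to $F_4$ by an arc whose interior misses both, and let $R$ be a regular neighbourhood of the union. The $\Lambda$-covering is trivial over $R$. So every diffeomorphism supported in $R$ has a lift supported over $R$, and therefore lies in $\cM$. Since $R$ has genus $3$, the claim follows from (M1).
\end{proof}

\begin{lemma}\label{lma:square}
We have $t_\gamma^2\in[\cM,\cM]$.
\end{lemma}

\begin{proof}
Apply (M3) with $\Sigma_1=F_1$ and $\Sigma_2=F_2\natural F_3\natural F_4$. Choose $v_i,v_i'\in\Pi$ with $\ell(v_i)=\alpha_i$ and $\ell(v_i')=\alpha_i'$. For $x\in\pi_1F_1$ we have
\[
\rho(u_iv_i(x))=\rho(\alpha_i)^{-1}\rho(u_i(x))\rho(\alpha_i)
=\bar u_i^{-1}\big(\bar u_i\,\rho(x)\,\bar u_i^{-1}\big)\bar u_i=\rho(x).
\]
Also, $u_iv_i$ fixes $\pi_1\Sigma_2$ modulo $\ncl{\partial F_1}$. Thus $u_iv_i\in\cM$, and in the same way $u_i'v_i'\in\cM$. As $\Pi$ commutes with $\Mod(P)$,
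\[
\prod_i[u_iv_i,u_i'v_i']=t_\gamma^2\,v,\qquad v=\prod_i[v_i,v_i'].
\]
The loop $\ell(v)=\partial F_2$ is simple, so $v=t_{c'}t_{c''}^{-1}t_{\partial F_1}^j$. These three curves are disjoint from $F_4$. They are killed by $\rho$, because $\partial F_1$ and $\partial F_2$ are. Lemma~\ref{lma:kernel} now gives $v\in[\cM,\cM]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
Write $F^\circ=F'\natural T$, where $T$ is the last handle of $F_4$, with generators $d,e$. Part (a) holds because $\sigma$ is a non-trivial element of the simple group $\Alt_n$, which normally generates $\Lambda$.

Let $\mathcal K$ be the kernel of $\rho$ on $\pi_1F'$, and put $\rho'=\rho\circ t_\gamma$. On $\pi_1F_3$ the maps $\rho$ and $\rho'$ agree and are onto. Hence $\rho'(\mathcal K)$ is a normal subgroup of $\Lambda$. Choose $z\in\pi_1F_3$ with $\rho(z)=\rho(a_1)^{-1}$. Then $a_1z\in\mathcal K$, and
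\[
\rho'(a_1z)=\sigma\rho(a_1)\sigma^{-1}\rho(a_1)^{-1}
\]
is a non-trivial element of $\Alt_n$. It follows that $\rho'(\mathcal K)=\Lambda$. Since $\Lambda$ is finitely presented, we can choose $w_1,\dots,w_m\in\mathcal K$ that normally generate $\mathcal K$ in $\pi_1F'$ and whose images under $\rho'$ generate $\Lambda$.

The classes $t_d,t_e,s_{w_1},\dots,s_{w_m}$ lie in $\cM$. By Lemma~\ref{lma:square}, $t_\gamma^2$ is a product of commutators in $\cM$. Append to this product the trivial commutators
\[
[t_d,\id],\ [t_e,\id],\ [s_{w_1},\id],\ \dots,\ [s_{w_m},\id].
\]
This defines the $f_i,f_i'$ and gives (b). The map $\rho$ factors through the coinvariants. There $d$ and $e$ vanish by (M2), and then every $w_j$ vanishes by (M4). These elements normally generate $\ker\rho$, which proves (c).

For (d) we compute modulo $\ncl d$. The class $t_\gamma s_{w_j}t_\gamma^{-1}$ fixes $\pi_1F'$ and sends $e$ to $e\,t_\gamma(w_j)$. If $f$ is a word in these classes, then $\rho(f(e))$ is the same word in the elements $\rho'(w_j)$. These generate $\Lambda$.
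\end{proof}

\section{Proving \texorpdfstring{$\pi_1(X\setminus L_\lambda)\cong\Lambda/\ncl\lambda$}{the main theorem}}\label{sec:proof}

Before constructing $X$, we deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:B}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $M\subset\Z^n$ be the lattice of vectors with coordinate sum $0$, and let $\Lambda=M\rtimes\Alt_n$. The normal closure of $\Alt_n$ contains $gv-v$ for all $g\in\Alt_n$ and $v\in M$. For $g=(1\,3\,4)$ and $v=\mathbf e_1-\mathbf e_2$ this is $\mathbf e_3-\mathbf e_1$, whose conjugates generate $M$. So Theorem~\ref{thm:B} applies. The normal closure of $\lambda=k(\mathbf e_1-\mathbf e_2)$ is $kM$. Hence $L_k:=L_\lambda$ has knot group $(M/kM)\rtimes\Alt_n$, of order $k^{n-1}n!/2$.
\end{proof}

Fix the data of Proposition~\ref{prop:algebra}. Cap $F^\circ$ with a disc $D_0$ to get $F$, and take $E$, $L$ and $\tau$ from Proposition~\ref{prop:block}. By Lemma~\ref{lma:exact} we may represent the $f_i,f_i'$ by elements of $\cG$, which we denote by the same letters.

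Let $B$ be a closed surface of genus $g$ containing $\Delta$ and a second, disjoint disc $\Delta_0$. Choose a base point $b$ just outside $\Delta$ near $2i$, and use it to identify the nearby fibres with $F$. The fundamental group of the complement of the two discs has standard generators with the single relation $\partial\Delta\cdot\partial\Delta_0=\prod[\beta_i,\beta_i']$. Over this complement take the flat fibration with holonomy
\[
\beta_i\mapsto f_i,\qquad\beta_i'\mapsto f_i',\qquad\partial\Delta\mapsto\tau^2.
\]
Over $\Delta$ we glue in $E$.

By Proposition~\ref{prop:algebra}(b) and Lemma~\ref{lma:exact}, the holonomy around $\partial\Delta_0$ is generated by a Hamiltonian supported in $\Int F^\circ$, which we may take to be periodic in time. Let $t\in\R/\Z$ be the angular coordinate on $\Delta_0$, and let $\chi_2$ be a radial function that is $0$ near the centre and $1$ near the boundary. The form $\omega_F+d(\chi_2H_t\,dt)$ on $F\times\Delta_0$ is fibred and is flat near the boundary. For a suitable such Hamiltonian $H_t$ it has the required holonomy, and we glue it in.

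We obtain a fibration $\pi:W\to B$ of a closed four-manifold, with a fibred form $\Omega$. Fix $K$ such that $\omega=\Omega+K\pi^*\omega_B$ is symplectic, using Lemma~\ref{lma:Thurston}. By Proposition~\ref{prop:block}(b), the sphere $L$ is Lagrangian. The form $\Omega$ is flat over
\[
B^\flat=B\setminus(U_+\cup U_-\cup\Delta_0),
\]
and the holonomy group $\cH\subset\cG$ of $B^\flat$ is generated by $\tau$ and the $f_i,f_i'$.

\begin{remark}
With $\widehat E$ in place of $E$ we get an orbifold whose whole monodromy preserves $\rho$. The $\Lambda$-covering of the fibre then extends to a covering of this orbifold by a manifold. It is only after the exchange of cores that $\tau$ itself becomes a holonomy.
\end{remark}

\begin{lemma}\label{lma:push}
There is a closed disc $D_b\subset B\setminus(\Delta\cup\Delta_0)$ around $b$ with the following property. For each $f\in\cH$ there is a symplectomorphism $\Psi_f$ of $W$ that preserves $D_0\times B$, is the identity over $U_+\cup U_-$, and equals $f\times\id$ on $\pi^{-1}(D_b)=F\times D_b$.
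\end{lemma}

\begin{proof}
These conditions are stable under products and inverses. So it suffices to treat finitely many generators $f$, and then to take a disc that works for all of them.

Let $f$ be the holonomy of a loop in $B^\flat$. Choose a Hamiltonian isotopy $\psi_t$ of $B$, compactly supported in $B^\flat$, that moves $b$ along this loop. By Alexander's trick and the connectedness of $\mathrm{Sp}(2;\R)$, we can continue it by a local Hamiltonian isotopy fixing $b$ so that $\psi_1$ is the identity near $b$. Lift $\psi_t$ to $W$ by parallel transport.

In a flat chart $\omega=\omega_F+K\omega_B$, and the lifted vector field has no component along $F$. So the lift is symplectic. It preserves $D_0\times B$ and is the identity outside $\pi^{-1}(B^\flat)$. By flatness its time-one map is $f\times\id$ over a neighbourhood of $b$.
\end{proof}

Put
\[
W_0=W\setminus\big(\pi^{-1}(D_b)\cup(D_0\times B)\big).
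\]
This open set contains $L$ and is preserved by every $\Psi_f$.

Let $\varphi$ be an area-preserving diffeomorphism supported in $\Int F^\circ$. Consider the flat fibration over a one-holed torus with holonomies $\varphi$ and $\id$. Its boundary holonomy is trivial, so we can substitute it for $F\times D_b$ in $W$. The result is a fibration $W_\varphi\to B'$ over a surface of genus $g+1$. Extend $\omega_B$ from $B\setminus D_b$ to an area form on $B'$. Then $\Omega+K\pi^*\omega_{B'}$ is symplectic on $W_\varphi$ and equals $\omega$ on $W_0$. Applying $f$ to the fibres over the one-holed torus extends $\Psi_f$ to a diffeomorphism
\begin{equation}\label{eq:diffeo}
W_\varphi^\circ\longrightarrow W^\circ_{f\varphi f^{-1}}.
\end{equation}

\begin{lemma}\label{lma:group}
Let $\varphi$ represent $t_c$, where $c$ is non-separating. The quotient of $\pi_1(W_\varphi^\circ\setminus L)$ by the normal closure of the image of $\pi_1(\partial W_\varphi^\circ)$ is $\Lambda/\ncl{\rho(c)}$.
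\end{lemma}

\begin{proof}
Over $B'\setminus\Int\Delta$, the manifold $W^\circ_\varphi$ is an $F^\circ$-bundle with a section in $\partial W^\circ_\varphi=\partial F^\circ\times B'$. The fundamental group of this bundle is
\[
\pi_1F^\circ\rtimes\pi_1(B'\setminus\Int\Delta).
\]
By Proposition~\ref{prop:block}(d) and van Kampen's theorem, adding $E^\circ\setminus L$ kills exactly $\gamma^2$ and the loop of the section over $\partial\Delta$. Next we kill $\partial F^\circ$ and all loops in the section. What remains is the quotient by $\ncl{\gamma^2,\partial F^\circ}$ of the coinvariants of $\pi_1F^\circ$ under the $f_i,f_i'$ and $t_c$. By Proposition~\ref{prop:algebra}(c) and (M2), these coinvariants are $\Lambda/\ncl{\rho(c)}$. The elements $\gamma^2$ and $\partial F^\circ$ are already trivial there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
\emph{The manifold.}
Fix $\varphi$ representing $t_e$. The section $S\subset W_\varphi$ through the centre of $D_0$ is symplectic, has genus $g+1$ and has square zero. Take a smooth curve of bidegree $(2,g+2)$ in $\C P^1\times\C P^1$ and blow up $4g+8$ points on it. This gives a simply connected K\"ahler surface $Y$ with a curve $S_Y$ of genus $g+1$ and square zero. An exceptional sphere kills the meridian of $S_Y$, so $Y\setminus S_Y$ is simply connected.

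Rescale $Y$ so that $S$ and $S_Y$ have equal area, and let $(X,\omega)$ be the symplectic sum of $W_\varphi$ and $Y$ along them \cite{Go95}. The sum only changes a small neighbourhood of $S$, so $W_0$ is an open symplectic submanifold of $X$.

\emph{The spheres.}
Given $\lambda\in\Lambda$, Proposition~\ref{prop:algebra}(d) provides $f\in\cH$ with $\rho(f(e))=\lambda$. Define
\[
L_\lambda=\Psi_f^{-1}(L)\subset W_0\subset X.
\]
This is a Lagrangian sphere. We have $[L]=[C_+]-[C_-]$ in $H_2(W_0)$ by Proposition~\ref{prop:block}(c). Since $\Psi_f$ preserves $W_0$ and fixes $C_\pm$, it follows that $[L_\lambda]=[L]$.

\emph{The groups.}
As $Y\setminus S_Y$ is simply connected, $\pi_1(X\setminus L_\lambda)$ is obtained from $\pi_1(W^\circ_\varphi\setminus L_\lambda)$ by killing the image of $\pi_1(\partial W^\circ_\varphi)$. The diffeomorphism \eqref{eq:diffeo} maps $L_\lambda$ to $L$, and $f\varphi f^{-1}$ represents $t_{f(e)}$. So Lemma~\ref{lma:group} gives
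\[
\pi_1(X\setminus L_\lambda)\cong\Lambda/\ncl{\rho(f(e))}=\Lambda/\ncl\lambda.
\]
In the same way $\pi_1(X\setminus L)\cong\Lambda$, with $\gamma$ corresponding to $\sigma$. This group surjects onto $\pi_1X$, where $\gamma$ is trivial. Since $\sigma$ normally generates $\Lambda$, the manifold $X$ is simply connected.

\emph{The form $\omega'$.}
Let $\eta$ be a Thom form of $C_+$ with compact support in $W_0\cap\pi^{-1}(U_+)$. Then $\int_L\eta=\pm1$. Hence there is a one-form $\xi$, compactly supported in $W_0$, such that $\eta+d\xi$ restricts to an area form on $L$. Fix $\varepsilon>0$ so small that the forms
\[
\omega+\varepsilon\eta+t\varepsilon\,d\xi,\qquad t\in[0,1],
\]
are symplectic. For $t=1$ the sphere $L$ is symplectic. Moser's argument gives an isotopy, supported in $W_0$, that takes $L$ to a sphere $L'$ which is symplectic for $\omega'=\omega+\varepsilon\eta$. Each $\Psi_f$ is the identity on the support of $\eta$, so it preserves $\omega'$ on $W_0$. Thus $\Psi_f^{-1}(L')$ is $\omega'$-symplectic and isotopic to $L_\lambda$.
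\end{proof}

\begin{remark}
Taking $\lambda=\sigma$ shows that the same homology class contains a Lagrangian sphere with simply connected complement. Theorem~\ref{thm:B} also applies to $\Lambda=G^n\rtimes\Alt_n$ for every finitely presented perfect group $G$. Indeed, killing $\Alt_n$ identifies commuting copies of $G$, so the quotient is an abelian quotient of $G$.
\end{remark}

\section{Some comments on the groups that do not occur}\label{sec:comments}

So far we have passed from the orbifold to the sphere. The opposite direction gives Theorem~\ref{thm:C}. It is a non-abelian version of the classical fact that the cardinality of an even set of nodes is divisible by four.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\widehat X$ be the orbifold of Section~\ref{subsec:orb}, with a compatible almost complex structure. A representation $\varrho:\pi_1(X\setminus L)\to U(m)$ defines a flat orbifold bundle $V$ on $\widehat X$. Let $\sigma$ be the meridian, and let $\nu$ be the dimension of the $(-1)$-eigenspace of the involution $\varrho(\sigma)$. Let $D$ be the Dirac operator of the almost complex structure, and $D_V$ its twist by $V$. Kawasaki's index theorem \cite{Ka81} gives
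\[
\operatorname{ind}D_V=m\int_{\widehat X}\operatorname{Td}+\frac12\cdot\frac{\operatorname{tr}\varrho(\sigma)}{\det_\C(1-(-\id_{\C^2}))}
=m\int_{\widehat X}\operatorname{Td}+\frac{m-2\nu}{8}.
\]
Subtracting $m$ times the same formula for the trivial line bundle, we find
\[
\operatorname{ind}D_V-m\operatorname{ind}D=-\frac{\nu}{4}.
\]
The left-hand side is an integer.
\end{proof}

If $X$ is simply connected, the meridian normally generates $\pi_1(X\setminus L)$. This group therefore has no non-trivial unitary representation of dimension at most three. In particular it has no non-trivial abelian quotient, no dihedral quotient and no quotient isomorphic to $\Alt_5$. For $SO(3)$-representations, compare Kronheimer--Mrowka \cite{KM93} and the discussion in \cite{HR24}. So neither cyclic branched covers nor Fox colourings can detect the knotting in Theorem~\ref{thm:A}.

\end{document}
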